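\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\K{\mathbb{K}}
\def\M{{\cal M}}
\def\N{{\cal N}}
\def\pt{\mathrm{pt}}
\def\ev{\mathrm{ev}}

\begin{document}

\title{Lines in an $A_1$-neck and minimal fillings of the unit cotangent bundle of a sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:}

We prove that for every $n \geq 3$, a strong symplectic filling of the unit cotangent bundle of $S^n$ which contains no pseudo-holomorphic sphere of positive Chern number is exact and diffeomorphic to the disc cotangent bundle of $S^n$. This covers all Stein, Liouville, symplectically aspherical and Calabi-Yau fillings. As a consequence, in a closed symplectic manifold with vanishing first Chern class, every hypersurface of contact type modelled on the link of an ordinary double point bounds such a disc bundle. The proof closes the neck with a quadric and localizes the rational curves of the resulting manifold.

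\medskip
{\small Keywords: Symplectic fillings, ordinary double points, rational curves. AMS Classification: 53D35, 53D45.}

\section*{Introduction}

The unit cotangent bundle $S^*S^n$ is the contact boundary of a neighbourhood of any Lagrangian sphere. It is also the link of the ordinary double point, or $A_1$-singularity, of complex dimension $n$. This paper is about the symplectic manifolds that it bounds. The disc bundle $D^*S^n$ is one of them, and others are obtained by blowing up. The problem is to decide whether $D^*S^n$ is, up to diffeomorphism, the only minimal one.

For $n=2$ the answer is positive, by the work of McDuff \cite{McD1}, see also \cite{Hind}. In higher dimensions, uniqueness theorems begin with that of Eliashberg, Floer and McDuff for the standard sphere \cite{McD2}. It has been extended to subcritically fillable manifolds \cite{BGZ} and to unit cotangent bundles of tori \cite{BGM}, \cite{GKZ}; links of quotient singularities are studied in \cite{GN}, \cite{Zhou}. For $S^*S^n$, Kwon and Zehmisch \cite{KZ} treated odd values of $n$ under an additional geometric hypothesis on the filling. Kwon and Oba \cite{KO} proved that aspherical fillings are simply connected for every $n \geq 3$, and obtained uniqueness for $n=3$ under a topological hypothesis which holds for Stein fillings. To our knowledge, the problem was open for Liouville fillings in every dimension $n \geq 3$, and for even $n \geq 4$ it was open already for Stein fillings.

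We solve it for all $n \geq 3$ (Theorem \ref{theomain}). A filling is called minimal when it contains no pseudo-holomorphic sphere of positive Chern number, which is the symplectic counterpart of having a nef canonical class. Every minimal filling turns out to be exact and diffeomorphic to $D^*S^n$. We do not determine its symplectomorphism type. It follows that in a closed manifold with $c_1 + s[\omega] = 0$, $s \geq 0$, every hypersurface of contact type contactomorphic to $S^*S^n$ bounds a copy of $D^*S^n$ (Corollary \ref{corclosed}). It also follows that the contact link recognizes the ordinary double point among hypersurface singularities (Corollary \ref{corsing}), an instance of the type of question studied in \cite{McL}.

The sign condition on $c_1$ comes from the localization theorem of Welschinger \cite[Theorem 4.1]{Wel}. He splits a manifold of nonpositive first Chern class along an $A_1$-neck, compares the curves which cross the neck with the lines of a quadric, and finds that their index is too small for them to reach the Lagrangian sphere inside. There, the inside of the neck is known and the outside is arbitrary. Here, the inside is the unknown filling, and the outside is the neighbourhood of a quadric $D$. The same sign condition now makes the index of the rational curves of the filling too small for them to reach a surface, whereas a line which meets $D$ twice is trapped in $D$. These two localizations force exactness. The intersection form of the filling is then read on the space of lines, where the product of two intersection numbers becomes a symmetric function of the four classes involved. Such a form has rank at most one.

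Several tools are borrowed. Capping a filling and sweeping it out with rational curves is the method of \cite{McD2}, and the quadric cap appears in \cite{KZ}, \cite{KO}. Our proof of simple connectivity is a version of the argument of \cite{KO}, and the use of the $h$-cobordism theorem follows \cite{McD2}, \cite{BGZ}. The cylinder map of a family of lines is classical in algebraic geometry \cite{BD}, as is the use of associativity for classes annihilated by the hyperplane class \cite{Bea}.

Section \ref{secneck} defines minimal fillings and closes them up. Section \ref{secloc} contains the localization and the proof of exactness. It is the only place where virtual fundamental classes occur, and it may be skipped for Stein or Liouville fillings. Section \ref{seclines} studies the space of lines. The last section determines the diffeomorphism type and gives the applications.

\tableofcontents

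\section{Fillings of an $A_1$-neck}
\label{secneck}

Throughout the paper $n \geq 3$, and $\K$ denotes an arbitrary field. We first fix the class of fillings under study, and then attach a cap to them.

\subsection{Minimal fillings}

Let $Q = \{ z \in \C^{n+1} \, \vert \, \sum z_j^2 = 0 \}$ and let $\overline{Q} \subset \C P^{n+1}$ be its closure. Then $D = \overline{Q} \setminus Q$ is a smooth quadric of complex dimension $n-1$, with normal bundle ${\cal O}_D (1)$. Taking real and imaginary parts identifies $Y = Q \cap \{ |z| = 1 \}$ with $S^*S^n$. The standard Liouville form of $\C^{n+1}$ restricts to a constant multiple $\alpha_0$ of the canonical contact form.

The manifold $Y$ is simply connected and stably parallelizable. Apart from the degrees $0$ and $2n-1$, its nonzero integral homology groups are
$$H_{n-1} (Y) = H_n (Y) = \Z \text{ if $n$ is odd}, \qquad H_{n-1} (Y) = \Z/2\Z \text{ if $n$ is even}.$$

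\begin{defi}
A filling is a compact connected symplectic manifold $(W, \omega)$ with boundary $Y$, such that $\omega = d\lambda$ near $Y$, the Liouville field of $\lambda$ points outwards and $\lambda \vert_Y = f \alpha_0$ for some positive function $f$. It is exact if $[\omega] = 0 \in H^2 (W ; \R)$.
\end{defi}

Call an $\omega$-compatible almost complex structure $J$ on $W$ adapted if a neighbourhood of $Y$ is foliated by hypersurfaces transverse to the Liouville field, one of which is $Y$, whose contact planes are $J$-invariant. Adapted structures always exist.

\begin{defi}
A filling is minimal if, for some adapted $J$, every $J$-holomorphic sphere $u$ of $W$ satisfies $c_1 (u) \leq 0$.
\end{defi}

{\bf Examples:}

1) If $\omega$ vanishes on $\pi_2 (W)$, then $W$ is minimal. This includes Stein and Liouville fillings.

2) If $c_1 + s \omega$ vanishes on $\pi_2 (W)$ for some $s \geq 0$, then $W$ is minimal.

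3) The blow-up of $Q$ at its vertex, and the blow-ups of $D^*S^n$ at interior points, give fillings which are not diffeomorphic to $D^*S^n$. They contain holomorphic spheres with Chern numbers $n-2$ and $n-1$ respectively.

\subsection{Closing the neck}

Set $t = |z|^2 / (1 + |z|^2)$. The Fubini-Study form, suitably normalized, identifies $Q \setminus \{ 0 \}$ with the part $\{ 0 < t < 1 \}$ of the symplectization $(Y \times \R_+^* , d (t \alpha_0))$. Let $W$ be a filling, rescaled so that $f < \frac{1}{2}$. We obtain a closed symplectic manifold
$$X = W \cup \{ f \leq t < 1 \} \cup D .$$
It contains the closed tubular neighbourhood $\N = \{ t \geq \frac{1}{2} \} \cup D$ of $D$ in $\overline{Q}$. In the terminology of \cite{Wel}, $X \setminus D$ is the inner piece of a manifold split along the neck $Y$, and $D$ is the space of Reeb orbits at its end. All almost complex structures on $X$ will be compatible with the symplectic form and equal to the complex structure of $\overline{Q}$ on $\N$.

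Fix a line $\ell_0 \subset D$ and a general point $p \in D$. Denote by $h$, $\ell$ and $\pt$ the classes Poincar\'e dual in $X$ to $D$, $\ell_0$ and $p$. The degree of $\beta \in H_2 (X ; \Z)$ is $h (\beta)$. Lines of $D$ have degree one and Chern number $n$.

We write $I^* = H^* (W , Y ; \K) = H^* (X , \N ; \K)$, and use the same letter for an element of $I^*$ and for its image in $H^* (X ; \K)$. The intersection form of $W$ is $a \cdot b = \int_X a \cup b$ for $a , b \in I^*$. Since $h$ and $\ell$ are supported on $D$,
\begin{equation}
\label{eqsupport}
a \cup h = a \cup \ell = 0 \text{ for every } a \in I^*, \qquad h \cup \ell = \pt .
\end{equation}\begin{lemma}
\label{lemmalines}
Let $J$ be an almost complex structure on $X$ as above.

1) A nonconstant $J$-holomorphic sphere has nonnegative degree, and has degree zero if and only if it is disjoint from $D$.

2) Spheres contained in $\N$ are regular, and the evaluation map at one marked point is a submersion at such spheres.

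3) There is exactly one stable map of genus zero and degree one with two marked points sent to $p$ and to $\ell_0$ respectively. It is a line of $D$, it is transversally cut out, and its sign is positive.
\end{lemma}

{\bf Proof:}

Part 1 is positivity of intersections, together with the ampleness of the normal bundle of $D$. Part 2 holds because $\overline{Q} \setminus \{ 0 \}$ is homogeneous, so that its tangent bundle is globally generated.

A stable map as in part 3 has one component of degree one, and its other nonconstant components avoid $D$. The component of degree one therefore passes through $p$ and through a point of $\ell_0$. It meets $D$ twice, hence is a line of $D$. By connectedness and stability there is no other component. The line $\ell_0$ meets the tangent hyperplane of $D$ at $p$ in a single point, so exactly one line of $D$ joins $p$ to $\ell_0$. Transversality within $D$ holds for general $p$ by homogeneity. Transversality in the normal direction holds because a section of ${\cal O}_{\C P^1} (1)$ may be prescribed at two points. The sign is positive since $J$ is integrable on $\N$. $\square$

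\begin{lemma}
\label{lemmaextension}
If $W$ is minimal, then $X$ carries a structure $J$ as above for which every sphere of degree zero has nonpositive Chern number.
\end{lemma}

{\bf Proof:}

Start from an adapted structure which makes $W$ minimal. Extend its foliation to $X \setminus (W \cup D)$ by graphs over $Y$ which are the level sets of $t$ in $\N$. The tangent bundle splits symplectically into the contact planes of the leaves and their orthogonal complements. Both $J$ near $Y$ and the standard structure on $\N \setminus D$ preserve this splitting, so we may interpolate between them on each summand. Every leaf is then strictly $J$-convex. If a nonconstant sphere disjoint from $D$ left $W$, it would touch from the inside the outermost leaf that it meets, which is impossible. Hence it lies in $W$. $\square$

\section{Localization and exactness}
\label{secloc}

In this section $\K = \Q$, the filling $W$ is minimal, and all cohomology classes have even degree.

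\subsection{Localization of rational curves}

We use the genus zero Gromov-Witten invariants $\langle x_1 , \dots , x_r \rangle_\beta \in \Q$ of the closed symplectic manifold $X$, as constructed in \cite{FO}, \cite{LT}. They are symmetric, multilinear, and have the following properties.

\medskip
$G_1$: They vanish unless $\sum \deg x_i = 2 (n - 3 + r + c_1 (\beta))$ and $\beta$ is the class of a $J$-holomorphic stable map of genus zero, for every compatible $J$.

$G_2$: $\langle x , y , z \rangle_0 = \int_X x \cup y \cup z$. If $\beta \neq 0$, then $\langle 1 , y , z \rangle_\beta = 0$, and $\langle x , y , z \rangle_\beta = x (\beta) \langle y , z \rangle_\beta$ when $\deg x = 2$.

$G_3$: Let $(e_i)$, $(e^i)$ be dual bases of the even cohomology. The sum
$$F_A (x_1 , x_2 \, \vert \, x_3 , x_4) = \sum_{\beta + \beta' = A} \sum_i \langle x_1 , x_2 , e_i \rangle_\beta \, \langle e^i , x_3 , x_4 \rangle_{\beta'}$$
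is invariant under all permutations of $x_1 , \dots , x_4$.

$G_4$: If the stable maps of class $\beta$ which meet given submanifolds dual to the $x_i$ are all simple, irreducible, regular and transversally cut out, then the invariant is their signed count.

\medskip
The next proposition expresses that the rational curves of $W$ avoid both $D$ and any general surface.

\begin{prop}
\label{proplocalization}
Let $\beta \neq 0$ be a class of degree zero and $b \in H^{2n-2} (X ; \Q)$. Then $\langle h , y , z \rangle_\beta = \langle b , y , z \rangle_\beta = 0$ for all $y , z$.
\end{prop}

{\bf Proof:}

The first invariant vanishes by $G_2$. Suppose that the second one does not, with $y$ and $z$ homogeneous. Then $\beta$ is represented by a stable map for the structure of Lemma \ref{lemmaextension}. All its components have degree zero, so $c_1 (\beta) \leq 0$. By $G_1$, $\deg y + \deg z = 2 + 2 c_1 (\beta) \leq 2$. One of the classes $y$, $z$ thus has degree zero, which contradicts $G_2$. $\square$

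\subsection{Exactness}

\begin{theo}
\label{theoexact}
Every minimal filling of $S^*S^n$, $n \geq 3$, is exact.
\end{theo}

{\bf Proof:}

The class $[\omega]$ vanishes on $Y$, hence comes from $H^2 (W , Y ; \R)$. By Poincar\'e-Lefschetz duality, it suffices to prove that the intersection form vanishes on $I^2 \times I^{2n-2}$. Suppose on the contrary that $a \in I^2$ and $b \in I^{2n-2}$ satisfy $a \cup b = \pt$.

Let $A$ be the class of the line given by part 3 of Lemma \ref{lemmalines}. By $G_4$, $\langle \pt , \ell \rangle_A = 1$. In every nonzero term of $F_A$, the classes $\beta$ and $\beta'$ have nonnegative degrees, so one of them has degree zero. Assume that each of the pairs $(x_1 , x_2)$ and $(x_3 , x_4)$ contains $b$ or $h$. By Proposition \ref{proplocalization}, the class of degree zero must then be zero, whence
$$F_A (x_1 , x_2 \, \vert \, x_3 , x_4) = \langle x_1 \cup x_2 , x_3 , x_4 \rangle_A + \langle x_1 , x_2 , x_3 \cup x_4 \rangle_A .$$
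Note that $b \cup b = 0$, because $4n - 4 > 2n$. Taking (\ref{eqsupport}) into account, the relations $F_A (a , b \, \vert \, b , h) = F_A (a , h \, \vert \, b , b)$ and $F_A (a , b \, \vert \, \ell , h) = F_A (a , h \, \vert \, b , \ell)$ become
$$\langle \pt , b , h \rangle_A = 0 \quad \text{and} \quad \langle \pt , \ell , h \rangle_A + \langle a , b , \pt \rangle_A = 0 .$$
By $G_2$, the first one reads $\langle \pt , b \rangle_A = 0$ and the second one reads $1 + a (A) \langle \pt , b \rangle_A = 0$. This is a contradiction. $\square$

\begin{rem}
The hypothesis $n \geq 3$ is needed. For $n = 2$, the minimal resolution of the $A_1$-singularity gives a minimal filling which is not exact. For $n=3$, the small resolutions are not fillings in our sense, since their K\"ahler forms are not exact on the boundary.
\end{rem}

\section{The space of lines}
\label{seclines}

In this section $W$ is an exact filling, and cohomology has coefficients in $\K$. We introduce the cylinder map, apply it to the intersection form, and then restrict to the lines through one point.

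\subsection{The cylinder map}

Choose $J$ generic outside $\N$. Let $\M$ be the space of unparametrized $J$-holomorphic spheres of $X$ of degree one and Chern number $n$, which we call lines. Let $\pi : P \to \M$ be the space of lines with one marked point, and let $\ev : P \to X$ be the evaluation map.

\begin{lemma}
\label{lemmamoduli}
The space $\M$ is a closed oriented manifold of dimension $4n - 6$, the map $\pi$ is an oriented $S^2$-bundle, and $p$ is a regular value of $\ev$.
\end{lemma}

{\bf Proof:}

The symplectic form is exact on $X \setminus D$, so its class is a multiple of $h$. All lines therefore have the same area, and every nonconstant sphere has degree at least one. Hence lines are simple and cannot bubble, and $\M$ is compact. For lines contained in $\N$, transversality is part 2 of Lemma \ref{lemmalines}. The other lines have an injective point outside $\N$, so transversality holds for generic $J$, see \cite[Chapter 3]{MS}. The dimension is $2 (n - 3 + c_1) = 4n - 6$. $\square$

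\medskip
The class $\xi = \ev^* h$ has degree one on the fibres of $\pi$. By the Leray-Hirsch theorem, $H^* (P)$ is a free module over $H^* (\M)$ with basis $1 , \xi$. We omit $\pi^*$ and the cup product from the notation, and write
$$\xi^2 = c \, \xi - c' , \qquad \ev^* x = T (x) \, \xi + U (x) \quad \text{for } x \in H^* (X),$$
with $c \in H^2 (\M)$, $c' \in H^4 (\M)$ and $T(x) , U(x) \in H^* (\M)$. The cylinder map $T = \pi_* \ev^*$ lowers the degree by two. Geometrically, it sends a cycle to the family of lines which meet it. In particular, part 3 of Lemma \ref{lemmalines} gives
\begin{equation}
\label{eqone}
\int_\M T (\pt) \, T (\ell) = 1 .
\end{equation}

\begin{lemma}
\label{lemmacylinder}
For all $a , b \in I^*$,
$$T (ab) = - c \, T (a) \, T (b) \qquad \text{and} \qquad T (a) \, T (\pt) = c \, T (a) \, T (\ell) .$$
\end{lemma}

{\bf Proof:}

For every $x \in H^* (X)$ we have
$$\ev^* (hx) = \big( c \, T (x) + U (x) \big) \, \xi - c' \, T (x),$$
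so that $U (x) = T (hx) - c \, T (x)$. Since $ha = 0$, we get $U (a) = - c \, T (a)$ and $c' \, T (a) = 0$. Thus $\ev^* a = T (a) (\xi - c)$. As $(\xi - c) \, \xi = - c'$, it follows that $\ev^* (ax) = T (a) \, U (x) \, (\xi - c)$, that is
$$T (ax) = T (a) \, \big( T (hx) - c \, T (x) \big) .$$
Take $x = b$ and then $x = \ell$, and use (\ref{eqsupport}). $\square$

\subsection{The intersection form}

\begin{theo}
\label{theoform}
Over every field, the intersection form of an exact filling of $S^*S^n$ vanishes outside $I^n \times I^n$. On $I^n \times I^n$ it has rank at most one if $n$ is even, and vanishes if $n$ is odd.
\end{theo}

{\bf Proof:}

Let $a , b \in I^*$ have degrees adding up to $2n$, so that $ab = (a \cdot b) \, \pt$. By (\ref{eqone}) and Lemma \ref{lemmacylinder},
$$a \cdot b = \int_\M T (ab) \, T (\ell) = - \int_\M c \, T (a) \, T (b) \, T (\ell) = - \int_\M T (\pt) \, T (a) \, T (b) .$$
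Let $a' , b'$ be a second such pair. Applying this formula to $a' , b'$ and multiplying by $a \cdot b$ gives
\begin{equation}
\label{eqfour}
(a \cdot b) (a' \cdot b') = - \int_\M T (ab) \, T (a') \, T (b') = \int_\M c \, T (a) \, T (b) \, T (a') \, T (b') .
\end{equation}
Denote the last integral by $\Phi (a , b , a' , b')$. It is defined for any four elements of $I^*$, and it is graded symmetric in them. By Lemma \ref{lemmacylinder} it vanishes when $ab = 0$.

If $\deg a > n$, then $a^2 = 0$, and $(a \cdot b)^2 = \Phi (a , b , a , b) = \pm \Phi (a , a , b , b) = 0$. This proves the first assertion.

Now let the four classes have degree $n$. If $n$ is even, exchanging $b$ and $b'$ in (\ref{eqfour}) gives $(a \cdot b) (a' \cdot b') = (a \cdot b') (a' \cdot b)$. All the $2 \times 2$ minors of the form vanish, so its rank is at most one.

If $n$ is odd, then $a \cdot a = 0$. Away from characteristic two this is graded commutativity. In characteristic two it reduces to the case $\K = \Z/2\Z$, where $a^2 = Sq^1 Sq^{n-1} a = 0$ because $X$ is orientable. Hence $(a \cdot b)^2 = \pm \Phi (a , a , b , b) = \pm (a \cdot a) (b \cdot b) = 0$. $\square$

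\begin{cor}
\label{corhomology}
The map $H_j (Y ; \K) \to H_j (W ; \K)$ is onto for $j \neq n$, and also for $j = n$ if $n$ is odd. In particular, $H_j (W ; \K) = 0$ unless $j \in \{ 0 , n-1 , n \}$.
\end{cor}

{\bf Proof:}

Under Poincar\'e-Lefschetz duality, $H_j (W ; \K) \to H_j (W , Y ; \K)$ is the adjoint of the intersection form on $I^{2n-j} \times I^j$. It therefore vanishes in the stated degrees. It remains to recall the homology of $Y$, and that the fundamental class of $Y$ dies in $W$. $\square$

\subsection{Lines through a point}

When $n$ is odd, Corollary \ref{corhomology} leaves open the possibility that the fibre of $S^*S^n \to S^n$ survives in $W$, as it does in a small resolution for $n = 3$. We exclude this now. Recall that a smooth quadric of complex dimension $2j \geq 0$ contains linear subspaces of complex dimension $j$. Their self-intersection is $1$ if $j$ is even and $0$ if $j$ is odd.

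\begin{prop}
\label{propodd}
If $n = 2m + 1$, the restriction $H^{n-1} (W ; \K) \to H^{n-1} (Y ; \K)$ is not onto.
\end{prop}

{\bf Proof:}

Suppose that it is onto. Let $\Lambda \subset D$ be a general linear subspace of complex dimension $m$. By the Mayer-Vietoris sequence, there is a class $x \in H^{2m} (X)$ whose restriction to $D$ is dual to $\Lambda$.

Let $\M_p = \ev^{-1} (p)$. By Lemma \ref{lemmamoduli}, this is a closed oriented manifold of dimension $2n - 4$. Let $P_p \to \M_p$ be the pull-back of the bundle $P$, and let $\sigma$ be its tautological section, which $\ev$ sends to $p$. We compute $\int_{P_p} \ev^* (x^2)$ in two ways.

Let $S \in H^2 (X)$ be dual to $\ev_* [P_p]$. By (\ref{eqone}), $S$ takes the value $1$ on $\ell_0$. The same holds for every line of $D$, since $\ell_0$ was arbitrary and $\ev_* [P_p]$ does not depend on the regular value $p$. Lines generate $H_2 (D)$, so $S - h$ vanishes on $D$. Moreover $I^2 \cong H_{2n-2} (W) = 0$ by Corollary \ref{corhomology}. Hence $S = h$, and
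\begin{equation}
\label{eqfirst}
\int_{P_p} \ev^* (x^2) = \int_X h \, x^2 = \Lambda \cdot \Lambda .
\end{equation}

On the other hand, both $\xi$ and $\ev^* x$ vanish on $\sigma$, so that $\ev^* x = T (x) \, \xi$ on $P_p$. Let $D' \subset \M_p$ be the set of lines through $p$ which are contained in $D$. It is a smooth quadric of complex dimension $2m - 2$. Let $P' \subset P_p$ be its preimage. A line which is not contained in $D$ meets $D$ only once, transversally, and so $\ev^{-1} (D) = \sigma \cup P'$ in $P_p$. Near $D'$, the space $\M_p$ consists of the lines of $\overline{Q}$ through $p$, and there the divisor $\ev^* D$ is reduced. Thus $\xi$ is dual to $[\sigma] + [P']$, and
$$\int_{P_p} \ev^* (x^2) = \int_{P_p} T (x) \, \xi \, \ev^* x = \int_{P'} T (x) \, \ev^* x = \int_{D'} T (x)^2 .$$
The restriction of $T (x)$ to $D'$ is dual to the set $\Lambda'$ of lines of $D$ through $p$ which meet $\Lambda$. This set is the projection from $p$ of the intersection of $\Lambda$ with the tangent hyperplane of $D$ at $p$. It is therefore a linear subspace of $D'$ of complex dimension $m-1$, and
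\begin{equation}
\label{eqsecond}
\int_{P_p} \ev^* (x^2) = \Lambda' \cdot \Lambda' .
\end{equation}
Since $m$ and $m-1$ have opposite parities, one of the numbers (\ref{eqfirst}), (\ref{eqsecond}) is $1$ and the other is $0$. This is absurd in any field. $\square$

\section{Topology of minimal fillings}

In the first two subsections, $W$ is still an exact filling. We determine its homotopy type and then its tangent bundle. The main theorem and its applications follow.

\subsection{Homotopy type}

\begin{prop}
\label{prophomotopy}
The manifold $W$ is simply connected and has the integral homology of $S^n$. If $n$ is odd, $H_n (Y ; \Z) \to H_n (W ; \Z)$ is an isomorphism. If $n$ is even, a generator of $H_n (W ; \Z)$ has self-intersection $\pm 2$.
\end{prop}

{\bf Proof:}

Let $g : S^2 \to X$ be a smooth map homotopic to $\ell_0$ and transverse to $\ev$. Let $B$ be the fibre product of $\ev$ and $g$, and let $P_B \to B$ be the pull-back of the bundle $P$. By (\ref{eqone}), which holds over $\Z$, the map $\ev : P_B \to X$ has degree one. The fundamental group of each component of $P_B$ is carried by the tautological section, on which $\ev$ factors through $g$. Hence $\ev$ lifts to the universal cover of $X$. Since its degree is one, $X$ is simply connected. As $Y$ and $\N$ are simply connected, van Kampen's theorem gives $\pi_1 (W) = \pi_1 (X) = 1$.

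Let $n$ be odd. The map $\K = H_{n-1} (Y ; \K) \to H_{n-1} (W ; \K)$ is onto by Corollary \ref{corhomology}, and is not injective by Proposition \ref{propodd}. Hence $H_{n-1} (W ; \K) = 0$. By duality $H_{n+1} (W , Y ; \K) = 0$, so the surjection $H_n (Y ; \K) \to H_n (W ; \K)$ is also injective. These statements hold over every field, and therefore over $\Z$.

Let $n$ be even, and use integer coefficients. By Corollary \ref{corhomology} and universal coefficients, the reduced homology of $W$ consists of a finite group $G = H_{n-1} (W)$ and a free group $H_n (W)$, of rank $r$ say. Since $H_n (Y ; \Q) = 0$, the intersection form is nondegenerate over $\Q$, so $r \leq 1$ by Theorem \ref{theoform}. Let $\Delta$ be its determinant, with $\Delta = 1$ if $r = 0$. Duality gives $H_n (W , Y) \cong \Z^r \oplus G$ and $H_{n-1} (W , Y) = 0$. The sequence of the pair reads
$$0 \to \Z^r \to \Z^r \oplus G \to \Z/2\Z \to G \to 0 .$$
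Counting orders yields $|\Delta| \, |G|^2 = 2$. Thus $G = 0$, $|\Delta| = 2$ and $r = 1$. $\square$

\subsection{The middle Chern class}

When four divides $n$, there are infinitely many vector bundles of rank $n$ over $S^n$ with Euler number two. The following lemma singles out the right one.

\begin{lemma}
\label{lemmachern}
If $n = 2k$ with $k$ even, then $c_k (W) = 0$.
\end{lemma}

{\bf Proof:}

Let $a$ generate $H^n (W , Y ; \Z)$, so that $a \cdot a = 2 \epsilon$ with $\epsilon = \pm 1$. The rational cohomology of $D$ is $\Q [h] / h^n$. That of $X$ therefore has the basis $1 , h , \dots , h^n , a$, with $ha = 0$ and $\int_X h^n = 2$.

We compare $X$ with the smooth quadric $X_0$ of complex dimension $n$, whose Chern classes we write $c_j (X_0) = \gamma_j h^j$. Both manifolds contain $D$ with the same normal bundle, and both have Euler characteristic $n + 2$. Hence
$$c_j (X) = \gamma_j h^j \text{ for } j \neq k , \qquad c_k (X) = \gamma_k h^k + \kappa a$$
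for some $\kappa \in \Q$. We must show that $\kappa = 0$.

The signatures of $X$ and $X_0$ are $1 + \epsilon$ and $2$. Let $C$ be the coefficient of $c_k^2$ in the polynomial $L_k$ of Hirzebruch, written in terms of Chern classes. Since $ha = 0$, the signature theorem gives
\begin{equation}
\label{eqsignature}
\epsilon - 1 = 2 \epsilon \, C \kappa^2 .
\end{equation}
The coefficient of the Pontryagin class $p_j$ in $L_j$ is
$$s_j = (2 / \pi)^{2j} \, (1 - 2^{-2j} + 3^{-2j} - \cdots),$$
and the coefficient of $p_{k/2}^2$ in $L_k$ is $\frac{1}{2} (s_{k/2}^2 - s_k)$, see \cite[\S 1]{Hir}. If all Chern classes other than $c_k$ are set to zero, then $p_{k/2} = \pm 2 c_k$ and $p_k = c_k^2$. Therefore $C = 2 s_{k/2}^2 - s_k$. From $s_1 = \frac{1}{3}$, $s_2 = \frac{7}{45}$ and $s_4 = \frac{127}{4725}$, we get $C = \frac{1}{15}$ for $k = 2$ and $C = \frac{61}{2835}$ for $k = 4$. For $k \geq 6$, the alternating sums in $s_{k/2}$ and $s_k$ lie between $\frac{63}{64}$ and $1$, so that $C > \frac{1}{2} (2 / \pi)^{2k}$. In all cases $C > 0$, and if $\epsilon = 1$ then (\ref{eqsignature}) gives $\kappa = 0$.

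Suppose that $\epsilon = -1$, so that $C \kappa^2 = 1$. By Proposition \ref{prophomotopy}, $H_n (W ; \Z)$ is generated by a sphere, on which $c_k$ takes the value $\pm 2 \kappa$. The $k$-th Chern number of a complex bundle over $S^{2k}$ is divisible by $(k-1)!$, see \cite{Bott}. So $2 \kappa$ is a nonzero multiple of $(k-1)!$. For $k = 2$ and $k = 4$, we would have $(2 \kappa)^2 = 60$ and $(2 \kappa)^2 = \frac{11340}{61}$, and neither is the square of an integer. For $k \geq 6$, we would have
$$1 = C \kappa^2 > \tfrac{1}{8} \, ((k-1)!)^2 \, (2 / \pi)^{2k} ,$$
but the right-hand side exceeds $7$ for $k = 6$ and increases with $k$. Hence $\epsilon = -1$ does not occur. $\square$

\subsection{Diffeomorphism type and applications}

\begin{theo}
\label{theomain}
For every $n \geq 3$, every minimal filling of $S^*S^n$ is exact and diffeomorphic to $D^*S^n$.
\end{theo}

{\bf Proof:}

Let $W$ be such a filling. It is exact by Theorem \ref{theoexact}. By Proposition \ref{prophomotopy} and the theorems of Hurewicz and Whitney, $H_n (W ; \Z)$ is generated by an embedded sphere $\Sigma$ in the interior of $W$. Let $\nu$ be its normal bundle. The complement of an open tubular neighbourhood of $\Sigma$ is a cobordism of dimension $2n \geq 6$. It is simply connected, as are its two boundary components, and its relative homology vanishes by excision. By the $h$-cobordism theorem \cite{Mil}, $W$ is diffeomorphic to the disc bundle of $\nu$. It remains to identify $\nu$.

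If $n$ is odd, Proposition \ref{prophomotopy} allows us to take for $\Sigma$ a section of $S^*S^n \to S^n$, pushed into a collar of $Y$. In the corresponding collar of $D^*S^n$, this sphere is the graph of a one-form. Hence $\nu \cong TS^n$.

Let $n$ be even, so that $\nu$ has Euler number $\pm 2$. The stably trivial oriented bundles of rank $n$ over $S^n$ are the multiples of $TS^n$ in $\pi_{n-1} (SO (n))$. The bundles $TS^n$ and $-TS^n$ have diffeomorphic disc bundles. It therefore suffices to prove that the class of $\nu$ in $\widetilde{KO} (S^n)$ vanishes. Note that $\nu$ is stably isomorphic to $TW \vert_\Sigma$.

If $n \equiv 2 \pmod 4$, the group $\widetilde{KO} (S^n)$ has order at most two. The sphere bundle $Y$ of $\nu$ is stably parallelizable, so the pull-back of $\nu$ to $Y$ is stably trivial. The $n$-skeleton of $Y$ is $S^{n-1}$ with an $n$-cell attached by a map of degree $\pm 2$, and the projection to $\Sigma$ collapses $S^{n-1}$. By the exact sequence of this cofibration, the class of $\nu$ is divisible by two, hence is zero.

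If $n = 2k \equiv 0 \pmod 4$, then $\widetilde{KO} (S^n) \cong \Z$ is detected by the Pontryagin class $p_{k/2}$, see \cite{Bott}. We have $p_{k/2} (W) = \pm 2 c_k (W)$, which vanishes by Lemma \ref{lemmachern}. $\square$

\medskip
In the definition of $A_1$-singular almost complex structures in \cite{Wel}, the neck is required to bound a copy of $D^*S^n$. Under the sign condition on $c_1$, the smooth part of this requirement is automatic.

\begin{cor}
\label{corclosed}
Let $(M , \omega)$ be a closed connected symplectic manifold of dimension $2n \geq 6$ such that $c_1 (M) + s [\omega] = 0 \in H^2 (M ; \R)$ for some $s \geq 0$. Then every hypersurface of contact type of $M$ which is contactomorphic to $S^*S^n$ separates $M$. The side of which it is the convex boundary is exact and diffeomorphic to $D^*S^n$.
\end{cor}

{\bf Proof:}

If the hypersurface separates, that side is a minimal filling and Theorem \ref{theomain} applies. Otherwise, cutting $M$ along it gives a connected cobordism $V$ whose two boundary components carry the same contact form $\alpha$. Let $W_0 \subset T^*S^n$ be the fibrewise star-shaped domain with boundary form $\alpha$, and glue it to the concave end of $V$. This produces a filling $W = W_0 \cup V$. The class $c_1 + s [\omega]$ vanishes on $W_0$ and on $V$, hence on $W$ since $H^1 (Y ; \R) = 0$. So $W$ is minimal, and it is exact by Theorem \ref{theoexact}. Again because $H^1 (Y ; \R) = 0$, its symplectic form has a primitive which restricts to $\alpha$ on the boundary. By Stokes' formula, $W$ and $W_0$ have the same volume, which is absurd. $\square$

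\begin{cor}
\label{corsing}
Let $Z$ be the link of an isolated singular point of a hypersurface of $\C^{n+1}$, $n \geq 3$. Suppose that there is a Liouville cobordism with concave end $Z$ and convex end $S^*S^n$, for instance that $Z$ is contactomorphic to $S^*S^n$. Then the singular point is an ordinary double point.
\end{cor}

{\bf Proof:}

Gluing the Milnor fibre to the cobordism gives an exact filling of $S^*S^n$. Any isolated hypersurface singularity other than $A_1$ deforms to $A_2$, see \cite{AGV}. Its Milnor fibre then contains two vanishing cycles with intersection number $\pm 1$ and self-intersection $0$ or $\pm 2$. On their span, the rational intersection form has rank two. This contradicts Theorem \ref{theoform}. $\square$

\end{document}
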